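# CHARACTERIZATION OF THE SCATTERING DATA FOR THE SELFADJOINT SCHRÖDINGER OPERATOR ON THE HALF LINE WITH A SHORT-RANGE POTENTIAL

Claude

*Autonomous unpublished manuscript*

**Abstract**: We study the scalar Schrödinger operator on the half line with an arbitrary selfadjoint boundary condition and a real potential for which $\int(1+x)V^2$ is finite and $\int V$ converges. This class contains every potential bounded by a multiple of $(1+x)^{-1-\epsilon}$. The potential need not have a first moment, there may be infinitely many bound states, and the scattering matrix need not have a limit at zero energy. We prove that such operators are in one-to-one correspondence with the scattering data satisfying three explicit conditions. The main step is a strong Szegő theorem for Schrödinger operators, which identifies the spectral measures of all potentials with $\int(1+x)V^2<+\infty$.

**Mathematics Subject Classification (2020):** 34A55 34L25 34L40 81U40

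**Keywords:** inverse scattering, characterization, short-range potential, phase shift, small-energy behavior, sum rule, strong Szegő theorem

**Short title:** Short-range inverse scattering on the half line

## 1. INTRODUCTION

The subject of this paper is the half-line Schrödinger equation
$$-\psi''+V(x)\,\psi=k^2\psi,\qquad x\in\mathbf R^+:=(0,+\infty),\tag{1.1}$$
with a real-valued scalar potential $V$. A selfadjoint boundary condition at the origin is either the Dirichlet condition
$$\psi(0)=0\tag{1.2}$$
or, for some real $\alpha$, the condition
$$\psi'(0)=\alpha\,\psi(0).\tag{1.3}$$
We write $V\in L^2_1$ if
$$\int_0^\infty(1+x)\,V(x)^2\,dx<+\infty,$$
and $V\in\mathcal P$ if in addition $\int_0^RV$ has a finite limit as $R\to+\infty$. The class $\mathcal P$ contains all short-range potentials, i.e. those with $|V(x)|\le C(1+x)^{-\theta}$ for some $\theta>1$.

Primes and overdots indicate derivatives in $x$ and in $k$, respectively, and $E=k^2$ is the energy. The letter $c$ stands for positive constants that may change from line to line. We let
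$$\mathcal Hu(k):=\frac1\pi\,\text{p.v.}\!\int_{\mathbf R}\frac{u(p)}{k-p}\,dp,\qquad Q[u]:=\frac1{2\pi}\iint_{\mathbf R^2}\frac{|u(k)-u(p)|^2}{(k-p)^2}\,dk\,dp .$$
The Sobolev space $H^{1/2}$ consists of all $u\in L^2(\mathbf R)$ with $Q[u]<+\infty$.

For integrable $V$, let $f(k,x)\sim e^{ikx}$ be the Jost solution. The Jost function $F(k)$ is $f(k,0)$ under (1.2) and $[f'(k,0)-\alpha f(k,0)]/(ik)$ under (1.3). The phase shift $\delta(k):=-\arg F(k)$ is chosen odd, continuous for $k>0$, and zero at infinity. If $V\in\mathcal P$ is not integrable, we define $\delta$ as the limit in $L^2_{\rm loc}(\mathbf R^+)$ of the phase shifts of $V\mathbf 1_{[0,R]}$. We will show that this limit exists. The scattering matrix is $S=-e^{2i\delta}$ under (1.2) and $S=e^{2i\delta}$ under (1.3).

Let $\varphi(k,x)$ be the solution with initial values $(\varphi,\varphi')=(0,1)$ under (1.2) and $(1,\alpha)$ under (1.3), and let $\rho$ be the associated spectral measure. The negative eigenvalues are $-\kappa_j^2$, where the sequence $\kappa_1>\kappa_2>\cdots>0$ may be empty, finite, or infinite. Their weights are $w_j:=\|\varphi(i\kappa_j,\cdot)\|_2^{-2}>0$. We also let $w_0:=\|\varphi(0,\cdot)\|_2^{-2}\ge0$, which vanishes unless zero is an eigenvalue. The *scattering data* consist of $\delta$, the pairs $(\kappa_j,w_j)$, and $w_0$.

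The characterization problem asks which data come from a given class of potentials. Our main result, Theorem 7.2, states that the data coming from $\mathcal P$ are exactly those with the following three properties, and that they determine $V$ and $\alpha$.

**(I)** For some constant $c_0$ the function $\eta(k):=k\,\delta(k)+c_0$ belongs to $H^{1/2}$, and $\epsilon^{-1}\int_0^\epsilon k\,\delta(k)\,dk\to0$ as $\epsilon\to0^+$.

**(II)** The bound states satisfy
$$B:=\sum_{j\ge1}\kappa_j^2\Big(j+|\log w_j|+\sum_{i<j}\log\frac{\kappa_i^2}{\kappa_i^2-\kappa_j^2}\Big)<+\infty.\tag{1.4}$$

**(III)** With
$$\mathcal F(k):=\exp\Big(\frac{\mathcal H\eta(k)}k\Big)\prod_{j\ge1}\Big(1+\frac{\kappa_j^2}{k^2}\Big),\tag{1.5}$$
we have $\sum_jw_j+\int_0^1k^2\mathcal F^{-2}dk<+\infty$ under (1.2), and $\sum_jw_j+\int_0^1\mathcal F^{-2}dk<+\infty$ under (1.3).

The classical characterization is due to Marchenko [14] and assumes a finite first moment. For $V=\pm(1+x)^{-\theta}$ this means $\theta>2$. Agranovich and Marchenko [1] treated matrix potentials, also allowing certain centrifugal terms, and Aktosun and Weder [4] treated matrix potentials with general boundary conditions. Stronger weights are considered in [16]. These theories depend on control of the scattering matrix at $k=0$. Aktosun, Klaus, and Weder proved that it is continuous there when the first moment exists [2] and differentiable when the second moment exists [3], and they stressed that such information is what the inverse problem requires. For $1<\theta\le2$, continuity at $k=0$, finiteness of the number of bound states, and Levinson's theorem can all fail. Conditions (I)–(III) are what replaces them.

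Two other lines of work are close to ours. The first is the inverse scattering theory of Miura potentials [9,12], which admits singular and oscillating potentials but concerns nonnegative operators and does not cover $\pm(1+x)^{-\theta}$ with $\theta\le2$. The second is the theory of sum rules. Killip and Simon [13] characterized the spectral measures of $L^2$ potentials, a class too large for scattering data to determine the potential. Ryckman [17] transferred the strong Szegő theorem of Golinskii and Ibragimov [10] to Jacobi matrices. His weighted $\ell^2$ condition is imposed on the tail sums of the coefficients, so that it again corresponds to $\theta>2$ and to finitely many eigenvalues. In our Theorem 5.2 the weighted condition is imposed on the potential itself.

We know of no earlier characterization of the scattering data for a class containing all short-range potentials. The weight $1+x$ cannot be lowered to a smaller power, because Wigner–von Neumann potentials with positive eigenvalues would then be admitted. We treat only the scalar equation; the corresponding matrix problem is not settled here.

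Our method is to move the boundary point from $0$ to $+\infty$ and to differentiate two functionals of the data along the way. This gives an identity for $\int xV^2$ with remainders that are not small at individual points $x$. We control them by averaging in $x$ where the energy dominates the potential, and by counting oscillations where it does not.

Section 2 collects identities for smooth potentials, and Section 3 contains estimates that are uniform in the potential. In Section 4 we prove that $\int xV^2$ is comparable to an explicit functional of the data. Section 5 characterizes the spectral measures, and Section 6 treats the phase shift and its small-$k$ behavior. The main theorem is proved in Section 7, and Section 8 gives explicit examples.

## 2. PROPERTIES OF SOLUTIONS

In Sections 2–6 the boundary condition is (1.2). Let $\mathcal S$ be the set of real smooth functions on $[0,+\infty)$ that decay, with all their derivatives, faster than any power. We put
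$$K(x):=\int_x^\infty V^2,\qquad d\rho_0:=\frac2\pi\,k^2\,dk\quad(k>0),$$
so that $\rho_0$ is the free spectral measure.

Let $V\in\mathcal S$. The Dirichlet operator on $(x,+\infty)$ has the Jost function $F(k,x):=e^{-ikx}f(k,x)$ and the Weyl function $m:=f'/f$. For real $k\ne0$ we write
$$F(k,x)=e^{-h(k,x)/2-i\delta(k,x)},\qquad g(k,x):=k\,h(k,x).$$
Here $h$ is even in $k$, while $g$ and $\delta$ are odd. The spectral measure of this operator consists of $e^hd\rho_0$ and of masses $w_j(x)$ at the eigenvalues $-\kappa_j(x)^2$. We abbreviate $t_j:=\kappa_j^2$.

We recall some standard facts [14, Ch. 3]. We have $F=1+\int_0^\infty A(x,t)e^{ikt}dt$, where $A$ is real, smooth, and rapidly decaying with all its derivatives. Hence $F$ has a differentiable large-$k$ expansion in powers of $1/(ik)$ with real coefficients. In particular, with constants depending on $V$,
$$|h|+|h'|+|k\dot h|=O\big((1+x)^{-2}k^{-2}\big),\qquad|k|\ge1,\tag{2.1}$$
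and $h,\dot h=O(x^{-2})$ uniformly in $|k|\le1$ as $x\to+\infty$. The Wronskian relation $\operatorname{Im}(f'\bar f)=k$ gives
$$\operatorname{Im}m=ke^h,\qquad\delta'=-k(e^h-1).\tag{2.2}$$
It also shows that $|k/F|$ is bounded for $|k|\le1$, uniformly in $x$. The function $f(0,\cdot)$ has finitely many positive zeros $z_1>z_2>\cdots$. The $j$th eigenvalue exists exactly for $x<z_j$, and $\kappa_j(x)\to0$ as $x\to z_j$. Sums over $j$ run over the eigenvalues that exist.

We will use the functions
$$\Lambda(h):=e^h-1-h,\qquad\Lambda_*(h):=he^h-e^h+1,\qquad\Phi:=\Lambda_*-\Lambda,$$
the first two of which are nonnegative. With any sequence $(\kappa_j)$ we associate
$$b(k):=\sum_j\Big(\kappa_j-k\arctan\frac{\kappa_j}k\Big)=\sum_j\int_0^{\kappa_j}\frac{t^2\,dt}{k^2+t^2}.\tag{2.3}$$
Part (c) below is a form of the trace identities of Buslaev and Faddeev [6] in which the boundary terms cancel.

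**Proposition 2.1** *Assume that $V\in\mathcal S$. Then, at every $x\ge0$:*

(a) *The phase shift satisfies*
$$\eta(k,x):=k\,\delta(k,x)+\frac12\int_x^\infty V=\frac12\,\mathcal Hg-2b.\tag{2.4}$$

(b) *The bound-state data satisfy*
$$t_j'=-w_j,\qquad\frac{w_j'}{w_j}=2\kappa_j-2\sum_{i\ne j}\frac{w_i}{t_j-t_i}-2\int\frac{e^h-1}{k^2+t_j}\,d\rho_0.\tag{2.5}$$

(c) *We have*
$$K(x)=4\int\Lambda(h)\,d\rho_0+\frac{16}3\sum_j\kappa_j^3+4\sum_jw_j.\tag{2.6}$$

PROOF: After division by its Blaschke factors, $F$ is smooth in the closed upper half plane, tends to $1$ at infinity, and has at most a simple zero at $k=0$. It is then an outer function, and so
$$F(k,x)=\prod_j\frac{k-i\kappa_j}{k+i\kappa_j}\;\exp\Big(-\frac1{2\pi i}\int_{\mathbf R}\frac{h(p,x)}{p-k}\,dp\Big),\qquad\operatorname{Im}k>0.\tag{2.7}$$
Let $W:=\int_x^\infty V$. The Riccati equation $m'=V-k^2-m^2$ and the relation $m-ik=(\log F)'$ give
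$$\log F(i\kappa,x)=\frac W{2\kappa}-\frac V{4\kappa^2}-\frac{V'+K}{8\kappa^3}+O(\kappa^{-4}),\qquad\kappa\to+\infty.\tag{2.8}$$
Thus $W=-4\sum\kappa_j-\frac2\pi\int_0^\infty h\,dk$. Taking boundary values in (2.7) and using $k/(p-k)=p/(p-k)-1$, we obtain (a).

Since $m-ik\to0$ as $k\to i\infty$, the Herglotz representation reads
$$m(i\kappa,x)+\kappa=\sum_j\frac{w_j}{\kappa^2-t_j}+\int\frac{e^h-1}{k^2+\kappa^2}\,d\rho_0.\tag{2.9}$$
Insert (2.9) in the Riccati equation. Comparing the double poles and the simple poles at $\kappa^2=t_j$ gives (b).

By (2.8) and its $x$-derivative, the quantity $m+\kappa-2\kappa\log F+W$ equals $K/(4\kappa^2)+O(\kappa^{-3})$. By (2.7) and (2.9) it also equals
$$\frac1{\kappa^2}\sum_j\Big(w_j+\frac43\kappa_j^3\Big)+\int\frac{\Lambda(h)}{k^2+\kappa^2}\,d\rho_0+O(\kappa^{-4}).$$
Multiplying by $4\kappa^2$ and letting $\kappa\to+\infty$, we get (c). ∎

For $k>0$ define
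$$r:=\frac{ik-m}{ik+m},\qquad a:=\frac{e^{-ikx}(ikf+f')}{2ik},\qquad L:=\log|a|^2,\qquad\beta:=\arg(1+r).$$
Thus $r$ and $1/a$ are reflection and transmission coefficients for $V\mathbf 1_{[x,\infty)}$ on the full line. Direct computation gives
$$F=a(1+r),\qquad e^h=\frac{1-|r|^2}{|1+r|^2},\qquad L=-\log(1-|r|^2),\tag{2.10}$$
$$\frac{a'}a=\frac{V(1+r)}{2ik},\qquad r'=-2ikr+\frac{iV}{2k}(1+r)^2.\tag{2.11}$$
Dropping the nonnegative eigenvalue term in the full-line trace formula of Zakharov and Faddeev [18] (see also [13]), we have
$$4\int L(k,x)\,d\rho_0\le K(x).\tag{2.12}$$

The next proposition shows that $e^h-1$ and $\Phi(h)$ average to zero in $x$, up to errors proportional to $V$.

**Proposition 2.2** *Assume that $V\in\mathcal S$ and $k>0$. Then, with absolute constants $c$:*

(a) *We have $|h|\le L+2$, $\ |\beta|\le c\min\{1,L^{1/2}\}$, and $|k(e^h-1)-\beta'|\le|V|/k$.*

(b) *For every $x\ge0$,*
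$$\Big|\int_x^\infty k\,\Phi(h(k,y))\,dy\Big|\le c\,L(k,x)+\frac ck\int_x^\infty|V(y)|\,L(k,y)\,dy.\tag{2.13}$$

PROOF: Write $r=\varrho e^{i\phi}$. By (2.10),
$$|h|\le\log\frac{1+\varrho}{1-\varrho}\le L+\log4,\qquad|\beta|\le\arcsin\varrho,\qquad\varrho^2\le L.$$
The last claim in (a) follows from (2.2), (2.11), and $\arg F=\arg a+\beta$.

As a function of $\phi$, the quantity $e^h$ is the Poisson kernel at the point $-\varrho$. Since $h=-L-2\log|1+r|$, the means over $\phi$ of $e^h$, $h$, and $he^h$ are $1$, $-L$, and $L$. Hence both $\Lambda$ and $\Lambda_*$ have mean $L$. Regarding $h$ as a function of $r$, we see that
$$\Psi(r):=\int_0^\phi\Phi\big(h(\varrho e^{i\vartheta})\big)\,d\vartheta$$
is single valued in the unit disk and satisfies $|\Psi|\le cL$. Because $\Phi(h)=O(h^3)$, it is continuously differentiable at $r=0$ as well.

From (2.11) we get
$$\phi'=-2k+\frac V{2k}\operatorname{Re}\frac{(1+r)^2}r,\qquad\varrho'=\frac V{2k}(1-\varrho^2)\sin\phi,$$
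and therefore
$$\big|[\Psi(r)]'+2k\Phi\big|\le\frac{|V|}{2k}\Big(\frac{|\Phi|\,|1+r|^2}\varrho+(1-\varrho^2)\,|\partial_\varrho\Psi|\Big).\tag{2.14}$$
Both terms in parentheses are at most $cL$. For the first, if $\varrho\le1/2$ we use $\Phi=O(\varrho^3)$. If $\varrho\ge1/2$ we use $|\Phi|\le(1+e^h)(|h|+2)$, together with $(1+e^h)|1+r|^2\le5$ and $L\ge\log(4/3)$. For the second, we use $d\Phi/dh=\Lambda_*$, the bound $(1-\varrho^2)|\partial_\varrho h|\le6$, and the fact that $\Lambda_*\ge0$ has mean $L$. Integrating (2.14) gives (b). ∎

## 3. PRELIMINARIES

For a bounded sequence $(\kappa_j)$ we set
$$N(\kappa):=\#\{j:\kappa_j>\kappa\},\qquad\mathcal N:=\int_0^\infty2\kappa\,N(\kappa)^2\,d\kappa=\sum_j(2j-1)\kappa_j^2.$$
When the sequence comes from a potential, $N$ and $\mathcal N$ always refer to $x=0$. We begin with some facts about function spaces.

**Proposition 3.1** *Let $u\in H^{1/2}$ be real valued. Then:*

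(a) *If $u$ is odd, then $\int_0^\infty u^2\,dk/k\le Q[u]$.*

(b) *For each $\gamma>0$, the integral $\int_{\mathbf R}\Lambda(\gamma|u|)\,dk$ is bounded on bounded subsets of $H^{1/2}$.*

(c) *The mean oscillation of $u$ over $(-\epsilon,\epsilon)$ tends to zero as $\epsilon\to0$.*

*Furthermore:*

(d) *If $\mathcal N<+\infty$, the function in (2.3) satisfies*
$$\|b\|_{H^{1/2}}^2\le c(1+\kappa_1)\,\mathcal N,\qquad\mathcal Hb(k)=\frac k2\sum_j\log\Big(1+\frac{\kappa_j^2}{k^2}\Big).$$

(e) *A kernel $\mathcal K\ge0$ that is homogeneous of degree $-1$ and satisfies $\int_0^\infty\mathcal K(1,v)\,dv/v<+\infty$ defines a bounded operator on $L^2(\mathbf R^+,k\,dk)$.*

PROOF: For (a), integrate over $k,p>0$ the inequality
$$\frac{(u(k)-u(p))^2}{(k-p)^2}+\frac{(u(k)+u(p))^2}{(k+p)^2}\ge\frac{2u(k)^2+2u(p)^2}{(k+p)^2}.$$
Part (b) follows by expanding the exponential and using $\|u\|_p\le c\sqrt p\,\|u\|_{H^{1/2}}$ for $p\ge2$, a consequence of the Hausdorff–Young inequality. For (c), the squared mean oscillation over an interval $I$ is at most $\iint_{I\times I}|u(k)-u(p)|^2(k-p)^{-2}dk\,dp$.

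For (d), write $b(k)=\int_0^\infty N(t)\,t^2(k^2+t^2)^{-1}dt$. Its Fourier transform is $\pi\int_0^\infty tN(t)e^{-t|\xi|}dt$. Hilbert's inequality then gives
$$\|b\|^2_{H^{1/2}}\le c(1+\kappa_1)\iint\frac{tN(t)\,pN(p)}{(t+p)^2}\,dt\,dp\le c(1+\kappa_1)\,\mathcal N.$$
The formula for $\mathcal Hb$ holds because $\mathcal H$ maps $t/(k^2+t^2)$ to $k/(k^2+t^2)$. Part (e) is Minkowski's inequality. ∎

The scaling $V(x)\mapsto\tau^2V(\tau x)$ replaces $K(0)$, $h(k)$, $\kappa_j$, $w_j$ by $\tau^3K(0)$, $h(k/\tau)$, $\tau\kappa_j$, $\tau^3w_j$. It preserves all the classes considered in this paper. Until the end of Section 4 we assume
$$K(0)\le1,\qquad\text{and we set}\qquad\mathcal A:=1+\int_0^\infty xV^2\,dx=1+\int_0^\infty K\,dx.\tag{3.1}$$
For $V\in\mathcal S$, (2.6) then gives $\kappa_j<1$ and $w_j<1$. We introduce a parameter $M\ge1$. In these two sections the constants $c$ are absolute, and the constants $c_M$ depend only on $M$.

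Writing $s:=1+x$, we define a local momentum scale $\lambda(x)>0$ and a density $\nu(x)$ by
$$\lambda(x)^4:=\frac{M^2}{s^{9/4}}\Big(1+\int_0^\infty\min\{s,1+y\}^{5/4}\,V(y)^2\,dy\Big),\qquad\nu:=2\lambda+\frac{|V|}\lambda.\tag{3.2}$$
Local scales adapted to a potential are a familiar tool; see [7] for a related use. Let $\lambda_0:=\lambda(0)$, so that $M^2\le\lambda_0^4\le2M^2$. For $0<k\le\lambda_0$ define $X(k)$ and $T(k)$ by
$$\lambda(X(k))=k,\qquad T(k):=k\,(1+X(k)),$$
and put $X(k):=0$ for $k>\lambda_0$. Part (a) below shows that $X$ is well defined.

**Proposition 3.2** *Assume that $V\in L^2_1$ satisfies (3.1). Then:*

(a) *We have $\frac14\le-s\lambda'/\lambda\le\frac9{16}$, $\ s\lambda\ge1$, and $M^2K\le s\lambda^4\le2M^2$.*

(b) *We have $\int_0^\infty s\lambda^4dx\le8M^2\mathcal A$ and $\int_0^{\lambda_0}kT^2dk\le5M^2\mathcal A$. Moreover, $s\lambda^2\to0$ as $x\to+\infty$.*

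(c) *We have $\int_0^x\nu\le c\,s\lambda(x)$.*

PROOF: By (3.2), $s^{9/4}\lambda^4$ is nondecreasing, while
$$s\lambda^4=M^2\Big(s^{-5/4}+\int_0^\infty\min\{1,(1+y)/s\}^{5/4}\,V(y)^2\,dy\Big)$$
is nonincreasing. This gives (a). Integration of the last formula gives the first bound in (b), and the substitution $k=\lambda(x)$ gives the second. Since $s\lambda^4$ is monotone and integrable, $s^2\lambda^4\to0$.

By (a), for $y\le x$ the ratio $\lambda(y)/\lambda(x)$ lies between $[s/(1+y)]^{1/4}$ and $[s/(1+y)]^{9/16}$. Hence $\int_0^x\lambda\le\frac{16}7s\lambda(x)$, and
$$\int_0^x\frac{|V|}\lambda\le\Big(\int_0^x(1+y)^{5/4}V^2dy\Big)^{1/2}\Big(\int_0^x\frac{dy}{(1+y)^{5/4}\lambda(y)^2}\Big)^{1/2}\le\frac{s^{9/8}\lambda(x)^2}M\cdot\frac2{s^{1/8}\lambda(x)}.$$
This proves (c). ∎

The bound states will enter through the functions
$$\sigma(x):=\sum_jt_j(x),\qquad G(k,x):=\sum_j\frac{t_j(x)}{k^2+t_j(x)},\qquad G_0(k):=G(k,0).$$
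By (2.5), $G$ is nonincreasing in $x$.

**Proposition 3.3** *Assume that $V\in\mathcal S$ satisfies (3.1). Then:*

(a) *If $E\le\lambda(x)^2$, the integral of $\nu$ between any two zeros in $[0,x]$ of a nontrivial real solution at energy $E$ is at least $\pi$. Moreover,*
$$\int_0^xk\big(1+e^{h(k,y)}\big)\,dy\le c\,s\lambda(x),\qquad0<k\le\lambda(x).\tag{3.3}$$

(b) *We have $\mathcal N\le c\mathcal A$ and $\int_0^\infty kG_0^2\,dk\le c\mathcal N$.*

(c) *We have*
$$\int_0^\infty\frac{|V|\,\sigma}\lambda\,dx\le\frac{\mathcal A}M+c\,(\mathcal A\mathcal N)^{1/2},\qquad\int_0^\infty\nu\sigma\,dx\le c_M\mathcal A.\tag{3.4}$$

PROOF: The Prüfer angle defined by $\tan\vartheta=\lambda\psi/\psi'$ satisfies on $[0,x]$
$$\vartheta'=\lambda\cos^2\vartheta+\frac{E-V}\lambda\sin^2\vartheta+\frac{\lambda'}\lambda\sin\vartheta\cos\vartheta\le\nu,$$
because $|\lambda'|/\lambda\le1/s\le\lambda$. This proves the first claim. By Proposition 3.2(c), the solution has at most $c\,s\lambda(x)$ zeros in $[0,x]$. The argument of $f(k,\cdot)$ has the derivative $ke^h$, and $\operatorname{Re}f$ vanishes whenever this argument passes $\pi/2$ modulo $\pi$. Thus (3.3) follows.

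Let $\kappa<1$. By (2.6), at most $K(X(\kappa))/\kappa^3\le T(\kappa)$ indices satisfy $\kappa_j(X(\kappa))>\kappa$. The other indices counted by $N(\kappa)$ produce distinct zeros of $f(i\kappa,\cdot)$ in $[0,X(\kappa)]$. Hence $N\le cT$, and Proposition 3.2(b) with $M=1$ gives $\mathcal N\le c\mathcal A$. The second bound in (b) follows from Proposition 3.1(e) and
$$G_0(k)=\int_0^\infty\frac{2tk^2}{(k^2+t^2)^2}\,N(t)\,dt.$$

Separating the indices with $\kappa_j(x)>\lambda(x)$ from the rest, we find
$$\sigma\le K/\lambda+2\lambda^2G_0(\lambda).$$
By Proposition 3.2(a) we have
$$\int_0^\infty\frac{|V|K}{\lambda^2}\,dx\le\frac1M\int_0^\infty|V|(sK)^{1/2}dx\le\frac{\mathcal A}M,\qquad\int_0^\infty\frac{\lambda^2G_0(\lambda)^2}s\,dx\le4\int_0^\infty kG_0^2\,dk\le c\mathcal N.$$
Part (c) now follows from the Cauchy–Schwarz inequality and the bounds $\int sV^2\le\mathcal A$ and $\int s\lambda^4\le8M^2\mathcal A$. ∎

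The next estimate bounds $L(k,x)$ in terms of the data at $x=0$. Its logarithmic loss will be harmless.

**Proposition 3.4** *Assume that $V\in\mathcal S$ satisfies (3.1). Then there is a function $U\ge0$ on $(0,\lambda_0]$ such that, for all $x\ge0$,*
$$2+L(k,x)\le U(k)+8\log(1+x),\qquad\int_0^{\lambda_0}kU^2\,dk\le c_M\big(1+Q[g(\cdot,0)]\big).\tag{3.5}$$

PROOF: Let $\psi(k,x):=f(k,x)/f(k,0)$, and let $\mathbf H$ be the Dirichlet operator on $\mathbf R^+$. Fix a smooth compactly supported $u$ with $u(0)=1$. For $\operatorname{Im}E>0$,
$$\psi=u-(\mathbf H-E)^{-1}(-u''+Vu-Eu).$$
Thus, if $\|\chi\|_2\le1$, the function $\int\chi\psi\,dx$ has the form $C_0+C_1(E)+E\,C_2(E)$. Here $|C_0|\le c$, and $C_1,C_2$ are Cauchy transforms of measures of total variation at most $c$. For compactly supported $\chi$, Kolmogorov's weak-type inequality for the boundary values gives
$$\int_0^{\lambda_0}\Big|\int\chi\psi\,dx\Big|^{1/2}k\,dk\le c_M.\tag{3.6}$$

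For $0<k\le\lambda_0$ and $n=0,1,\dots$, let $R_n(k)$ be the maximum of $|\psi|+|\psi'|$ on $[n,n+1]$. Gronwall's inequality and $\|V\|_2\le1$ give, for $0\le y\le1$,
$$R_n\le c_M\big(|\psi(n)|+|\psi'(n)|\big),\qquad|\psi(n+y)-\psi(n)-y\psi'(n)|\le c_My^{3/2}R_n.$$
Therefore, for a small $d>0$ depending only on $M$,
$$R_n\le c_M\Big(\Big|\int_n^{n+d}\psi\Big|+\Big|\int_{n+d}^{n+2d}\psi\Big|\Big).$$
By (3.6), the function $R:=\sup_n(1+n)^{-4}R_n$ satisfies $\int_0^{\lambda_0}R^{1/2}k\,dk\le c_M$. Since $|a|\le|f(k,0)|\,(1+1/k)(1+x)^4R$, we may take
$$U:=2+|h(k,0)|+2\log(1+1/k)+2\log^+R.$$
The term $|h(k,0)|$ is controlled by Proposition 3.1(a). ∎

## 4. A TWO-SIDED ESTIMATE

In this section $V\in\mathcal S$ satisfies (3.1). For $i<j$ let $\ell_{ij}:=\log[t_i/(t_i-t_j)]$, and define the nonnegative functions
$$Q(x):=Q[g(\cdot,x)],\qquad P(x):=\sum_jt_j\log\frac1{w_j}+2\sum_{i<j}t_j\,\ell_{ij}.$$
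We measure the size of the data by
$$\mathcal D:=1+Q(0)+P(0)+\mathcal N.$$
Our aim is to prove that $\mathcal D$ is comparable to $\mathcal A$. We start from an exact identity.

**Proposition 4.1** *We have*
$$\int_0^\infty xV^2dx=\frac{Q(0)}\pi+\frac83P(0)+\sum_j\frac{16j-4}3\,t_j(0)+4e_1+8e_2+\frac{16}3e_3-\frac83e_4,\tag{4.1}$$
*where*
$$e_1:=\int_0^\infty\!dx\int\Phi(h)\,d\rho_0,\qquad e_2:=\int_0^\infty\!dx\sum_jw_j\kappa_j\int\frac{h\,d\rho_0}{(k^2+t_j)^2},\qquad e_3:=\int_0^\infty\!dx\int(e^h-1)\,G\,d\rho_0,$$
$$e_4:=\int_0^\infty\!dx\,\Big[\sum_jw_j\log\frac1{w_j}+2\sum_{i<j}\frac{w_it_j}{t_i}+2\sum_{i<j}w_j\ell_{ij}\Big].$$

PROOF: Away from the zeros of $f(0,\cdot)$, the map $x\mapsto g$ is continuously differentiable into $L^2(\mathbf R)$ and continuous into $H^1(\mathbf R)$. Near those zeros it remains continuous into $L^2$ and bounded in $H^1$, because $k/F$ is bounded for $|k|\le1$. Hence $Q$ is continuous and piecewise continuously differentiable. It also tends to zero at infinity.

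Since $Q=\int g\,\mathcal H\dot g\,dk$, we have $Q'=-2\int\dot g\,\mathcal Hg'\,dk$. Differentiating (2.4) and using (2.2) and (2.5), we get
$$-\mathcal Hg'=2k^2(e^h-1)+V+2\sum_j\frac{w_j\kappa_j}{k^2+t_j}.$$
The term $V$ contributes nothing to $Q'$, because $\int\dot g\,dk=0$. For the first term we use $\dot g=h+k\dot h$ and $h(e^h-1)=\Lambda+\Lambda_*$. An integration by parts, justified by (2.1), yields
$$\int_{\mathbf R}k^2(e^h-1)\,\dot g\,dk=\int_{\mathbf R}k^2\,[h(e^h-1)-3\Lambda]\,dk=\int_{\mathbf R}k^2(\Phi-\Lambda)\,dk.$$
Integrating the last term by parts as well, we arrive at
$$-\frac{Q'}\pi=4\int(\Lambda-\Phi)\,d\rho_0-8\sum_jw_j\kappa_j\int\frac{h\,d\rho_0}{(k^2+t_j)^2}.\tag{4.2}$$

The function $P$ vanishes for large $x$. It is continuous at each $z_j$. Indeed, $w_j=f'(i\kappa_j,x)^2/\int_x^\infty f(i\kappa_j,y)^2dy$ is bounded below by a multiple of $\kappa_j$ as $x\to z_j$, so that $t_j\log w_j\to0$. To differentiate $P$ we use (2.5) together with
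$$\ell_{ij}'=-\frac{w_i}{t_i}+\frac{w_i-w_j}{t_i-t_j},\qquad\frac{t_iw_j-t_jw_i}{t_i-t_j}+\frac{t_j(w_i-w_j)}{t_i-t_j}=w_j.$$
The result is
$$-P'=2\sum_j\kappa_j^3-2\int(e^h-1)\,G\,d\rho_0-2\sum_j(j-1)w_j+\Xi,\tag{4.3}$$
where $\Xi$ is the integrand of $e_4$.

The integrals $e_1,e_2,e_3$ converge absolutely by the bounds recalled in Section 2. The nonnegative integral $e_4$ is shown to be finite in the next proof, independently of (4.1). We now integrate (2.6), (4.2), and (4.3) over $x$ and use $\int w_j\,dx=t_j(0)$. This gives (4.1). ∎

**Proposition 4.2** *For every $M\ge1$ we have*
$$|e_1|+|e_2|+|e_3|\le\frac{c\,\mathcal A}M+c_M(\mathcal A\mathcal D)^{1/2},\qquad0\le e_4\le c\,\mathcal A.$$

PROOF: *The term $e_1$.* For fixed $k$ we split the $x$-integral at $X(k)$. If $k\le\lambda_0$, then $1+X(k)\le2M^2/k^4$. Hence, by (3.5), on $[0,X(k)]$ we have
$$|h|\le2+L\le U_1(k):=U(k)+8\log(2M^2/k^4).$$
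Using $|\Phi|\le(1+e^h)(|h|+2)$ and (3.3), we get $\int_0^{X(k)}k|\Phi|\,dx\le cU_1T$. On $[X(k),+\infty)$ we use (2.13). Since $T\ge1$, and since $x>X(k)$ means $k>\lambda(x)$, we obtain
$$|e_1|\le c\int_0^{\lambda_0}kU_1T\,dk+c\int_{\lambda_0}^\infty kL(k,0)\,dk+c\int_0^\infty|V(x)|\int_{\lambda(x)}^\infty L(k,x)\,dk\,dx.$$
The first term is at most $c_M(\mathcal A\mathcal D)^{1/2}$, by (3.5) and Proposition 3.2(b). By (2.12), the second is at most $c$ and the third is at most $c\int|V|K\lambda^{-2}dx\le c\mathcal A/M$.

*The term $e_2$.* In the $j$th summand we substitute $\kappa=\kappa_j(x)$, so that $w_j\,dx=-2\kappa\,d\kappa$. Each value of $\kappa$ occurs in $N(\kappa)$ summands. At the corresponding points $x$ we have $\kappa^3\le K(x)\le\mathcal A/(1+x)$. Hence (3.5) gives
$$|h(k,x)|\le U(k)+8\log(\mathcal A/\kappa^3),\qquad0<k\le1.$$
For $k>1$ we use $|h|\le1+\Lambda(h)$ and (2.6). Thus
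$$|e_2|\le c\int_0^1\kappa N(\kappa)\Big[1+\log\frac{\mathcal A}{\kappa^3}+\int_0^1\frac{\kappa k^2\,U(k)}{(k^2+\kappa^2)^2}\,dk\Big]d\kappa.$$
By Proposition 3.1(e), this is at most $c_M\mathcal N^{1/2}(\log\mathcal A+\mathcal D^{1/2})$. Since $\mathcal N\le\mathcal D$ and $\mathcal N\le c\mathcal A$, it is at most $c_M(\mathcal A\mathcal D)^{1/2}$.

*The term $e_3$.* We have
$$e_3=\frac2\pi\int_0^\infty k\,dk\int_0^\infty G\;k(e^h-1)\,dx.$$
By (3.3), the inner integral over $[0,X(k)]$ is bounded by $cG_0T$. On $[X(k),+\infty)$ we replace $k(e^h-1)$ by $\beta'$. By Proposition 2.2(a) and $G\le\sigma/k^2$, the total error is at most
$$\int_0^\infty|V|\int_{\lambda(x)}^\infty G\,dk\,dx\le\int_0^\infty\frac{|V|\,\sigma}\lambda\,dx,$$
which is estimated in (3.4).

It remains to treat $\int_{X(k)}^\infty G\beta'\,dx$, which we integrate by parts. For $k\le\lambda_0$ it is bounded by $cG_0\le cG_0T$, because $G$ is monotone and $\beta$ is bounded. For $k>\lambda_0$ it is bounded by
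$$\frac1{k^2}\Big(\sigma(0)\,|\beta(k,0)|+\int_0^\infty|\beta|\sum_jw_j\,dx\Big).$$
By Proposition 2.2(a) and (2.12), $\int_1^\infty|\beta(k,x)|\,dk/k\le c$ for all $x$. Hence the range $k>\lambda_0$ contributes at most $c\,\sigma(0)\le c\mathcal N$. Finally, $\int_0^{\lambda_0}kG_0T\,dk\le c_M(\mathcal A\mathcal N)^{1/2}$. This proves the bound for $e_3$.

*The term $e_4$.* Here we take $M=1$. Since $w\log(1/w)\le\kappa^3+3w\log(1/\kappa)$, the first sum contributes at most
$$\mathcal A+6\int_0^1\kappa N(\kappa)\log(1/\kappa)\,d\kappa\le c\mathcal A.$$
Since $\sum_{j>i}t_j/t_i\le2G_0(\kappa_i)$, the second sum contributes at most $c\int\kappa NG_0\,d\kappa\le c\mathcal N\le c\mathcal A$.

For the third sum, define
$$q(t,x):=\sum_{i:\,t_i(x)>t}\log\frac{t_i(x)}{t_i(x)-t},\qquad\text{so that}\qquad\int_0^\infty q(t,x)\,dt=\sigma(x).$$
For $0<t<t_j(0)$ let $x_j(t)$ be the solution of $t_j(x)=t$. Then
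$$\int_0^\infty\sum_{i<j}w_j\ell_{ij}\,dx=\sum_{j\ge2}\int_0^{t_j(0)}q(t,x_j(t))\,dt.$$
On the interval $[x_j(t),x_{j-1}(t))$ the sum defining $q$ runs exactly over $i<j$, and each of its terms increases with $x$. The endpoints of this interval are zeros of $f(i\sqrt t,\cdot)$. Proposition 3.3(a) therefore gives
$$q(t,x_j(t))\le\frac1\pi\int_{x_j(t)}^{x_{j-1}(t)}q(t,x)\,\nu(x)\,dx.$$
For fixed $t$ these intervals are disjoint. Summing over $j$ and integrating over $t$, we get the bound $\pi^{-1}\int\nu\sigma\,dx$, which is at most $c\mathcal A$ by (3.4). ∎

**Theorem 4.3** *There is an absolute constant $c$ such that every $V\in\mathcal S$ with $\int V^2\le1$ satisfies*
$$c^{-1}\mathcal A\le\mathcal D\le c\,\mathcal A.$$

PROOF: Both $\mathcal A$ and $\mathcal D$ are finite. Propositions 4.1 and 4.2, together with $\mathcal N\le c\mathcal A$, give
$$\mathcal A\le c\mathcal D+\frac{c\mathcal A}M+c_M(\mathcal A\mathcal D)^{1/2},\qquad\mathcal D\le c\mathcal A+c_M(\mathcal A\mathcal D)^{1/2}.$$
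Fix $M$ so large that $c/M\le1/2$. The two quadratic inequalities then give the result. ∎

## 5. THE SPECTRAL MEASURE

Let $\mathcal M$ be the set of measures on the energy axis that are finite on bounded sets and consist of the following parts:

- the measure $e^{h(k)}d\rho_0$ on $E>0$, where $h$ is real and even and $g:=kh\in H^{1/2}$;
- a mass $w_0\ge0$ at $E=0$;
- masses $w_j>0$ at points $-\kappa_j^2$ satisfying (1.4).

For $\rho\in\mathcal M$ we define
$$[\rho]:=\|g\|_{H^{1/2}}+B,\qquad\eta:=\tfrac12\mathcal Hg-2b.\tag{5.1}$$
By Proposition 3.1(d), $\eta$ is an even function in $H^{1/2}$.

**Proposition 5.1** *Assume that $V_n\to V$ weakly in $L^2(\mathbf R^+)$, and let $\rho_n$ and $\rho$ be the spectral measures. Then:*

(a) *$\rho_n\to\rho$ vaguely.*

(b) *If $\rho_n\in\mathcal M$ and $[\rho_n]\le C$ for all $n$, then $\rho\in\mathcal M$ and $[\rho]\le C$. Moreover, $\eta_n\to\eta$ weakly in $H^{1/2}$, and hence strongly in $L^2_{\rm loc}(\mathbf R)$.*

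PROOF: Solutions with fixed initial values converge locally uniformly, together with their derivatives. Since $V\in L^2$ is in the limit-point case, the Weyl functions converge for $\operatorname{Im}E>0$. This gives (a).

For (b), put $\kappa_{j,n}:=0$ if $\rho_n$ has fewer than $j$ negative mass points. Pass to a subsequence along which $g_n\to g$ weakly in $H^{1/2}$ and almost everywhere, and $\kappa_{j,n}\to\kappa_j$ for each $j$. By Proposition 3.1(b), the functions $e^{h_n}$ are bounded in $L^2$ on compact subsets of $\mathbf R^+$. They therefore converge to $e^{g/k}$ in $L^1$ on such sets. This identifies $\rho$ on $E>0$.

By (1.4), $j\kappa_{j,n}$ is bounded uniformly in $j$ and $n$. If $\kappa_j>0$, then (1.4) also keeps $w_{j,n}$ away from $0$ and $+\infty$, and keeps $\kappa_{j,n}$ away from $\kappa_{i,n}$ for $i<j$. Along a further subsequence these weights converge, and this identifies $\rho$ on $E<0$. Fatou's lemma and weak lower semicontinuity give $[\rho]\le C$.

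Finally, $b_n\to b$ pointwise for $k\ne0$, and $(b_n)$ is bounded in $H^{1/2}$. Hence $\eta_n\to\eta$ weakly. The limit is determined by $\rho$, so the whole sequence converges. ∎

We can now prove the strong Szegő theorem for (1.1).

**Theorem 5.2** *The map taking a potential to its Dirichlet spectral measure is a bijection from $L^2_1$ onto $\mathcal M$. The quantity $[\rho]$ is bounded on bounded subsets of $L^2_1$.*

PROOF: Injectivity is the Borg–Marchenko uniqueness theorem [14].

Let $V$ range over a subset of $\mathcal S$ that is bounded in $L^2_1$. After a fixed scaling we may assume (3.1). Theorem 4.3 bounds $Q[g]$ and $B$, and it remains to bound $\|g\|_2$. On $|k|\le1$ this follows from Proposition 3.1(a). On $|k|>1$ we have $g^2\le ck^2\Lambda(h)$ where $h\ge-1$, and $|g|\le ck^2\Lambda(h)$ where $h<-1$. By (2.6), $g$ is thus bounded in $L^1+L^2$, so its Fourier transform is bounded in $L^2(-1,1)$. The rest of the Fourier transform is controlled by $Q[g]$. Hence $[\rho]$ is bounded. Since $\mathcal S$ is dense in $L^2_1$, Proposition 5.1 shows that every $V\in L^2_1$ has $\rho\in\mathcal M$, with the asserted bound.

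For surjectivity, first let $\rho\in\mathcal M$ have $h\in C_c^\infty(\mathbf R)$, finitely many negative mass points, and $w_0=0$. Define $F$ by (2.7). Then $F(-k)/F(k)$ is smooth and unimodular on $\mathbf R$, is analytic at infinity, and equals $1$ at $0$ and at infinity. It satisfies Levinson's relation by the argument principle.

Marchenko's characterization theorem [14, §3.3] therefore provides a potential with this scattering function, the eigenvalues $-\kappa_j^2$, and any prescribed positive values of $\|f(i\kappa_j,\cdot)\|_2$. Its Jost function is $F$. The kernel of its Marchenko equation belongs to $\mathcal S$, and hence so does the potential. Because $w_j=4\kappa_j^2\|f(i\kappa_j,\cdot)\|_2^2/|\dot F(i\kappa_j)|^2$, we can prescribe the weights. Thus $\rho$ comes from a potential in $\mathcal S$.

Now let $\rho\in\mathcal M$ be arbitrary. We approximate it by measures $\rho_n$ of the special kind just considered. Choose an even $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ near zero. We have $Q[\chi g]\le2Q[g]+c\int g^2dk/|k|$, and by scaling the same holds for every dilate of $\chi$. By Proposition 3.1(a), the functions
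$$\chi_ng,\qquad\chi_n(k):=\chi(k/n)\,[1-\chi(nk)],$$
are bounded in $H^{1/2}$. Since $e^{\chi_nh}\le1+e^h$, we have $k^2e^{\chi_nh}\to k^2e^h$ in $L^1_{\rm loc}(\mathbf R)$. We mollify $\chi_ng$ with a sufficiently narrow even kernel and use Proposition 3.1(b). This gives odd functions $g_n=kh_n\in C_c^\infty(\mathbf R\setminus\{0\})$ with the same two properties.

We keep the first $n$ negative mass points of $\rho$. If $w_0>0$, we move that mass to $-\epsilon_n^2$, where $\epsilon_n\to0$ is so small that the new point is the last one and adds at most $1$ to (1.4). The resulting measures $\rho_n$ converge vaguely to $\rho$, and $[\rho_n]$ is bounded.

Let $V_n\in\mathcal S$ be their potentials. For $k\ge1$ we have $k^2\Lambda(h_n)\le\Lambda(|g_n|)$. For $0<k\le1$ we have $k^2\Lambda(h_n)\le k^2e^{h_n}+|g_n|$. Hence (2.6) and Proposition 3.1(b) show that $\|V_n\|_2$ is bounded. After a fixed scaling, Theorem 4.3 shows that $(V_n)$ is bounded in $L^2_1$. A weak limit point belongs to $L^2_1$, and by Proposition 5.1(a) its spectral measure is $\rho$. ∎

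## 6. THE PHASE SHIFT AND ITS SMALL-$k$ BEHAVIOR

By Theorem 5.2, formula (5.1) assigns a function $\eta\in H^{1/2}$ to every $V\in L^2_1$. In this section we relate it to the phase shift and read off the convergence of $\int V$ from its behavior at $k=0$.

**Proposition 6.1** *Assume that $V\in\mathcal P$. Then the phase shift exists, and*
$$k\,\delta(k)+\frac12\int_0^\infty V=\eta(k)\quad\text{almost everywhere}.\tag{6.1}$$
*If $V_n\in\mathcal P$, $V_n\to V$ in $L^2_1$, and $\int V_n\to\int V$, then $\delta_n\to\delta$ in $L^2_{\rm loc}(\mathbf R^+)$.*

PROOF: By Theorem 5.2 and Proposition 5.1, the map $V\mapsto\eta$ is continuous from $L^2_1$ to $L^2_{\rm loc}$. For $V\in\mathcal S$, (6.1) is (2.4). If $V\in L^2_1$ is integrable, we approximate it in both $L^1$ and $L^2_1$ by elements of $\mathcal S$. The Jost functions, and hence the phase shifts, converge uniformly on $k\ge\epsilon$ for each $\epsilon>0$. Thus (6.1) holds for such $V$. Applying this to $V\mathbf 1_{[0,R]}$ gives the existence of $\delta$ and (6.1) for all $V\in\mathcal P$. The last assertion follows from (6.1). ∎

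**Theorem 6.2** *Assume that $V\in L^2_1$. Then $V\in\mathcal P$ if and only if $\epsilon^{-1}\int_0^\epsilon\eta\,dk$ has a finite limit $c_0$ as $\epsilon\to0^+$. In that case $\int_0^\infty V=2c_0$, and*
$$\frac1\epsilon\int_0^\epsilon|k\,\delta(k)|\,dk\to0,\qquad\epsilon\to0^+.\tag{6.2}$$

PROOF: By scaling we may assume (3.1), and we take $M=1$. Fix an even smooth function $\omega$ supported in $\frac12\le|k|\le1$ with $\int\omega=1$, and put $\omega_\lambda(k):=\lambda^{-1}\omega(k/\lambda)$. We claim that, with $\lambda=\lambda(x)$ and with $c$ depending only on $\omega$,
$$\Big|\int_{\mathbf R}\omega_\lambda\,\eta\,dk-\frac12\int_0^xV\Big|\le c\,s\lambda^2.\tag{6.3}$$
Both sides are continuous in $V\in L^2_1$, so we may assume $V\in\mathcal S$. For $|k|\le\lambda$, formulas (2.2), (2.4), and (3.3) give
$$\Big|\eta(k,0)-\eta(k,x)-\frac12\int_0^xV\Big|=k^2\Big|\int_0^x(e^h-1)\,dy\Big|\le c\,s\lambda^2.$$

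It remains to estimate $\int\omega_\lambda\,\eta(k,x)\,dk$. We use (2.4) and the bounds
$$0\le b\le\frac1{3k^2}\sum_j\kappa_j^3,\qquad|\mathcal H\omega_\lambda(k)|\le\frac{c\,|k|}{k^2+\lambda^2},\qquad|h|\le c\,(\Lambda+\Lambda^{1/2}).$$
Together with (2.6) and the Cauchy–Schwarz inequality, they give
$$\Big|\int\omega_\lambda\,\eta(k,x)\,dk\Big|\le\frac{cK}{\lambda^2}+c\int_0^\infty\frac{k^2|h|}{k^2+\lambda^2}\,dk\le\frac{cK}{\lambda^2}+c\Big(\frac K\lambda\Big)^{1/2}.$$
Since $K\le s\lambda^4$ and $s\lambda\ge1$, this proves (6.3).

As $x\to+\infty$, $\lambda(x)$ decreases continuously to zero and $s\lambda^2\to0$. By Proposition 3.1(c), the difference between $\int\omega_\lambda\eta$ and $\lambda^{-1}\int_0^\lambda\eta$ also tends to zero. This gives the equivalence and the value of $\int V$. Then (6.2) follows from (6.1) and Proposition 3.1(c). ∎

## 7. CHARACTERIZATION OF THE SCATTERING DATA

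We pass from (1.2) to (1.3) by a Darboux transformation; see [8] for the general method.

**Proposition 7.1** *Fix $\gamma>0$. There is a bijection $(V,\alpha)\mapsto\tilde V$ from the pairs in $\mathcal P\times\mathbf R$ whose spectrum under (1.3) lies in $(-\gamma^2,+\infty)$ onto the potentials in $\mathcal P$ whose Dirichlet spectrum lies in $(-\gamma^2,+\infty)$. The phase shift of $(V,\alpha)$ exists, and*
$$d\tilde\rho=(E+\gamma^2)\,d\rho,\qquad\tilde\delta(k)=\delta(k)+\arctan(\gamma/k).\tag{7.1}$$

PROOF: For a potential in $L^2$, the logarithmic derivative of every nontrivial solution at energy $-\gamma^2$ tends to $\gamma$ or to $-\gamma$, by the Poincaré–Perron theorem [11, Ch. X].

Given $(V,\alpha)$, the solution $\varphi(i\gamma,\cdot)$ is positive and not square integrable. Hence $u:=\varphi'/\varphi$ tends to $\gamma$. The function $v:=u-\gamma$ satisfies $v'+(2\gamma+v)v=V$, and so
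$$|v(x)|\le Ce^{-\gamma x}+C\int_0^xe^{-\gamma(x-y)}|V(y)|\,dy.$$
Thus $v,v'\in L^2_1$, and $\tilde V:=V-2u'$ belongs to $\mathcal P$.

The map $\psi\mapsto\psi'-u\psi$ takes solutions for $V$ to solutions for $\tilde V$, and it preserves square integrability. Since $u(0)=\alpha$, the Dirichlet Weyl functions at $x=0$ satisfy
$$\tilde m=-\alpha+\frac{E+\gamma^2}{\alpha-m}.$$
The Herglotz function $1/(\alpha-m)$ has the measure $\rho$. This gives the first relation in (7.1).

Conversely, given $\tilde V$, its decaying solution $\tilde\psi$ at energy $-\gamma^2$ has no zeros on $[0,+\infty)$. Put $u:=-\tilde\psi'/\tilde\psi$. Then $v:=u-\gamma$ tends to zero and satisfies $-v'+(2\gamma+v)v=\tilde V$. For large $x$ we get $|v(x)|\le\int_x^\infty e^{-\gamma(y-x)}|\tilde V(y)|\,dy$. Hence $V:=\tilde V+2u'$ belongs to $\mathcal P$, and we set $\alpha:=u(0)$. The regular solution of $(V,\alpha)$ at $-\gamma^2$ is $\tilde\psi(0)/\tilde\psi$, which is positive and unbounded. So the spectrum lies in $(-\gamma^2,+\infty)$, and the two constructions are inverse to each other.

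Finally, apply the first construction to $V\mathbf 1_{[0,R]}$ with $R$ large. The resulting potential $\tilde V_R$ equals $\tilde V$ on $[0,R]$ and is $O(|v(R)|e^{-\gamma(x-R)})$ for $x>R$. Since $v,v'\in L^2_1$, we have $(1+R)v(R)^2\to0$. Thus $\tilde V_R\to\tilde V$ in $L^2_1$ and $\int\tilde V_R\to\int\tilde V$. With $f$ and $u$ referring to the truncated potential, the Jost solution of $\tilde V_R$ is $(f'-uf)/(ik-\gamma)$. Its value at $x=0$ is $kF(k)/(k+i\gamma)$. So the second relation in (7.1) holds for the truncations, and Proposition 6.1 lets us pass to the limit. ∎

We now come to the main result.

**Theorem 7.2** *Let $\delta$ be a real odd measurable function, let $\kappa_1>\kappa_2>\cdots>0$ be an empty, finite, or infinite sequence, and let $w_j>0$ and $w_0\ge0$. Then:*

(a) *These are the scattering data of a potential $V\in\mathcal P$ under (1.2) if and only if (I), (II), and the version of (III) for (1.2) hold. The potential is unique.*

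(b) *They are the scattering data of a pair $(V,\alpha)\in\mathcal P\times\mathbf R$ under (1.3) if and only if (I), (II), and the version of (III) for (1.3) hold. The pair is unique.*

(c) *The spectral measure consists of the masses $w_j$ and $w_0$ and, on $E>0$, of $\frac2\pi k^2\mathcal F^{-2}dk$ in case (a) and $\frac2\pi\mathcal F^{-2}dk$ in case (b).*

(d) *The scattering matrix $S$ determines $\delta$ and determines which of (1.2) and (1.3) holds. Hence $S$ and the bound-state data determine the potential and the boundary condition.*

PROOF: By Proposition 3.1(d) and $\mathcal H^2=-1$, the relation $\eta=\frac12\mathcal Hg-2b$ is equivalent to
$$g=-2\mathcal H\eta-4\mathcal Hb,\qquad\text{i.e.}\qquad e^{h}=\mathcal F^{-2}.\tag{7.2}$$
If $V\in\mathcal P$, then (I) follows from Proposition 6.1 and Theorem 6.2. Conditions (II) and (III) follow from Theorem 5.2 and (7.2).

Conversely, assume (I)–(III) and define $g$ by (7.2). Then $g$ is odd and belongs to $H^{1/2}$. By (III) and Proposition 3.1(b), the measure described in (c) is finite on bounded sets, so it belongs to $\mathcal M$. By Theorem 5.2 it is the spectral measure of a unique $V\in L^2_1$. By (I), the averages of $\eta$ over $(0,\epsilon)$ tend to $c_0$. Theorem 6.2 then gives $V\in\mathcal P$ and $\int V=2c_0$. By (6.1), the phase shift of $V$ is $\delta$. This proves (a), and (c) in that case.

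For (b), choose $\gamma$ larger than every $\kappa_j$. According to (7.1), the corresponding Dirichlet data are
$$\tilde\delta=\delta+\arctan(\gamma/k),\qquad\tilde\kappa_j=\kappa_j,\qquad\tilde w_j=(\gamma^2-\kappa_j^2)\,w_j,\qquad\tilde w_0=\gamma^2w_0.$$
Apply Proposition 3.1(d) to the one-term sequence $(\gamma)$. It shows that this substitution preserves (I) in both directions and that $k^2\tilde{\mathcal F}^{-2}=(k^2+\gamma^2)\mathcal F^{-2}$. Condition (II) is preserved as well, and the two versions of (III) are exchanged. Thus (b) and the remaining case of (c) follow from (a) and Proposition 7.1.

For (d), suppose that two of our operators have the same $S$. The difference of their phase shifts takes values in $\frac\pi2\mathbf Z$ and is locally in $H^{1/2}$ on $\mathbf R^+$. It has locally vanishing mean oscillation, and so it is constant there [5]. By (I) the constant is zero. The signs in $S=\pm e^{2i\delta}$ must then agree as well. ∎

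By (c), the potential and the boundary condition can be reconstructed from the scattering data by the Gel'fand–Levitan procedure [14, Ch. 2].

The following consequence contrasts with the regularity of $S$ at $k=0$ established in [2,3] under moment conditions.

**Theorem 7.3** *Let $0<\epsilon<1$, and let $\delta$ be real and odd. Assume that $k\delta+c_0\in H^{1/2+\epsilon}(\mathbf R)$ for some constant $c_0$ and that $k\delta(k)\to0$ as $k\to0$. Then $\delta$ is the Dirichlet phase shift of a potential in $\mathcal P$. It is also the phase shift of a pair in $\mathcal P\times\mathbf R$ under (1.3).*

PROOF: Condition (I) holds. The function $\mathcal H\eta$ is odd and Hölder continuous of order $\epsilon$, so $|\mathcal H\eta(k)/k|\le Ck^{\epsilon-1}$ for $k>0$. Take $\kappa_j=j^{-p}$ with $1<p<1/(1-\epsilon)$, and take $w_j=j^{-2}$. We have
$$\sum_{i<j}\log\frac{\kappa_i^2}{\kappa_i^2-\kappa_j^2}\le j\int_0^1\log\frac1{1-y^{2p}}\,dy,\tag{7.3}$$
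and so (II) holds. The product in (1.5) is at least $2^{k^{-1/p}-1}$, and $1/p>1-\epsilon$. Hence $\mathcal F$ is bounded below on $(0,1)$, and both versions of (III) hold. ∎

In particular, for small $k>0$ the phase shift may be any constant, or $\sin(\log k)$, or $\pm k^{-\theta}$ with $0<\theta<1$. Thus, as $k\to0^+$, the scattering matrix may tend to any point of the unit circle, oscillate, or wind infinitely often in either direction. By (6.2), the exponent $\theta=1$ is impossible in $\mathcal P$.

## 8. EXPLICIT EXAMPLES

We close with three examples for the Dirichlet condition. They show the roles of $w_0$, of (II), and of (III).

**Example 8.1** Let $\delta\equiv0$, with no negative eigenvalues and with $w_0>0$. Then $\mathcal F\equiv1$, and (I)–(III) hold. The Gel'fand–Levitan equation has a kernel of rank one, and it gives the potential of Moses and Tuan [15],
$$V(x)=-2\,\frac{d^2}{dx^2}\log\Big(1+\frac{w_0x^3}3\Big).$$
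This potential behaves like $6/x^2$ at infinity, so it belongs to $\mathcal P$ but has no first moment. Its integral is $0=2c_0$, as Theorem 6.2 requires. Its scattering matrix is that of $V\equiv0$, so $w_0$ cannot be omitted from the data.

**Example 8.2** Let $\delta\equiv0$, $\kappa_j=j^{-p}$, and $w_j=\exp(-j^q)$, with $p,q>0$. Condition (I) is trivial, and (III) holds because $\mathcal F\ge1$. By (7.3), condition (II) holds exactly when $\sum_jj^{-2p}(j+j^q)$ converges. Hence these data belong to a potential in $\mathcal P$ if and only if
$$p>1\qquad\text{and}\qquad q<2p-1.$$
Each such potential has infinitely many bound states and the same scattering matrix as $V\equiv0$.

**Example 8.3** For $0<\theta<1$ and real $\mu\ne0$, let $\delta:=-\operatorname{Im}\zeta$, where
$$\zeta(k):=\mu\,(-ik)^{-\theta}(1-ik)^{\theta-1}.$$
The function $k\zeta-i\mu$ belongs to $H^{1/2}$ and to the Hardy space of the upper half plane. Hence (I) holds with $c_0=\mu$, and $\mathcal H\eta=k\operatorname{Re}\zeta$. As $k\to0^+$,
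$$\delta(k)\sim-\mu\sin(\pi\theta/2)\,k^{-\theta},\qquad\frac{\mathcal H\eta(k)}k\sim\mu\cos(\pi\theta/2)\,k^{-\theta}.$$

If $\mu>0$, then (III) holds with no bound states. There is then a unique potential in $\mathcal P$ with this phase shift and no eigenvalues, and its integral is $2\mu$. If $\mu<0$, then (III) fails for every finite set of bound states, although by Theorem 7.3 it holds for suitable infinite sets. In this case every potential in $\mathcal P$ with the phase shift $\delta$ has infinitely many bound states. Condition (III) thus takes over the role of Levinson's theorem.

## References

[1] Z. S. Agranovich and V. A. Marchenko, *The inverse problem of scattering theory,* Gordon and Breach, New York, 1963.

[2] T. Aktosun, M. Klaus, and R. Weder, *Small-energy analysis for the self-adjoint matrix Schrödinger operator on the half line,* J. Math. Phys. **52**, 102101 (2011).

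[3] T. Aktosun, M. Klaus, and R. Weder, *Small-energy analysis for the selfadjoint matrix Schrödinger operator on the half line. II,* J. Math. Phys. **55**, 032103 (2014).

[4] T. Aktosun and R. Weder, *Direct and inverse scattering for the matrix Schrödinger equation,* Springer, Cham, 2021.

[5] H. Brezis and L. Nirenberg, *Degree theory and BMO. I. Compact manifolds without boundaries,* Selecta Math. (N.S.) **1**, 197–263 (1995).

[6] V. S. Buslaev and L. D. Faddeev, *Formulas for traces for a singular Sturm–Liouville differential operator,* Soviet Math. Dokl. **1**, 451–454 (1960).

[7] D. Damanik and C. Remling, *Schrödinger operators with many bound states,* Duke Math. J. **136**, 51–80 (2007).

[8] P. A. Deift, *Applications of a commutation formula,* Duke Math. J. **45**, 267–310 (1978).

[9] C. Frayer, R. O. Hryniv, Ya. V. Mykytyuk, and P. A. Perry, *Inverse scattering for Schrödinger operators with Miura potentials. I. Unique Riccati representatives and ZS-AKNS systems,* Inverse Problems **25**, 115007 (2009).

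[10] B. L. Golinskii and I. A. Ibragimov, *On Szegő's limit theorem,* Math. USSR Izv. **5**, 421–444 (1971).

[11] P. Hartman, *Ordinary differential equations,* Wiley, New York, 1964.

[12] R. O. Hryniv, Ya. V. Mykytyuk, and P. A. Perry, *Sobolev mapping properties of the scattering transform for the Schrödinger equation,* arXiv:1002.0540 (2010).

[13] R. Killip and B. Simon, *Sum rules and spectral measures of Schrödinger operators with $L^2$ potentials,* Ann. of Math. **170**, 739–782 (2009).

[14] V. A. Marchenko, *Sturm–Liouville operators and applications,* Birkhäuser, Basel, 1986.

[15] H. E. Moses and S. F. Tuan, *Potentials with zero scattering phase,* Nuovo Cimento **13**, 197–206 (1959).

[16] Ya. Mykytyuk and N. Sushchyk, *Description of the scattering data for Sturm–Liouville operators on the half-line,* Opuscula Math. **39**, 557–576 (2019).

[17] E. Ryckman, *A strong Szegő theorem for Jacobi matrices,* Commun. Math. Phys. **271**, 791–820 (2007).

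[18] V. E. Zakharov and L. D. Faddeev, *Korteweg–de Vries equation: a completely integrable Hamiltonian system,* Funct. Anal. Appl. **5**, 280–287 (1971).
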